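\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\MOD}{\mathrm{MOD}}
\newcommand{\AND}{\mathrm{AND}}
\newcommand{\OR}{\mathrm{OR}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\loss}{loss}

\title{\textbf{Computing AND with Two Layers of Modular Gates}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A $\MOD_m$ gate tests whether a weighted sum of its inputs lies in a prescribed set of residues modulo $m$. Constant-depth circuits of such gates are conjectured to need superpolynomial size to compute the AND of $n$ bits. Yet, to our knowledge, no superlinear lower bound on the number of gates was known even for two layers of $\MOD_6$ gates.

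We prove that these circuits need $\Omega((n/\log n)^{\log_2 3})$ gates, which is more than $n^{1.58}$ for large $n$. The weights and the accepting sets are arbitrary, and no symmetry is assumed. The same proof gives a bound of the form $n^{1+\varepsilon}$ for every bottom modulus, whenever the output modulus is twice an odd prime power.

By a different argument, we obtain a bound of $\Omega(n^{66/65})$ for every output modulus when the bottom gates are parities. This improves the bound $\Omega(n\log n)$ that follows from the polynomial Freiman--Ruzsa theorem. It also gives a randomized $2^{O(N^{65/66})}$-time algorithm for linear systems over $\F_2$ in $N$ variables with a modular constraint on the Hamming weight.
\end{abstract}

\section{Introduction}

Constant-depth circuits of AND, OR and NOT gates cannot count modulo a fixed integer in polynomial size. The opposite question, whether counting gates can efficiently compute a conjunction, is much less understood. It arises in the work of Barrington, Straubing and Th\'erien~\cite{BST} on computation over finite groups, and it remains open even for circuits with two layers.

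A \emph{$\MOD_m$ gate} is specified by integer weights $w_1,\dots,w_k$ and an \emph{accepting set} $A\subseteq\Z_m$. On input $y\in\{0,1\}^k$, it outputs $1$ if $\sum_i w_iy_i \bmod m$ belongs to $A$, and $0$ otherwise. A \emph{$\MOD_M\circ\MOD_m$ circuit} consists of a layer of $\MOD_m$ gates that read the input, followed by one $\MOD_M$ gate that reads this layer. Its \emph{size} is its number of gates. The moduli $M$ and $m$ are constants throughout.

If $M$ is a prime power, such circuits need exponential size to compute the $n$-bit conjunction $\AND_n$ (see \cite{BST,GT}). The proofs express the circuit as a short sum over a finite field, and they break down once $M$ has two prime divisors. In fact the statement itself breaks down: Idziak, Kawa{\l}ek and Krzaczkowski~\cite{IKK}, building on Barrington, Beigel and Rudich~\cite{BBR}, constructed $\MOD_6\circ\MOD_6$ circuits of size $2^{O(\sqrt n\log n)}$ for $\AND_n$. The best lower bound that we know of for these circuits is $\Omega(n)$~\cite{Therien,CGPT}.

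The same difficulty appears in constraint satisfaction. Brakensiek, Gopi and Guruswami~\cite{BGG} studied linear systems over $\F_2$ in which the solution must have a given Hamming weight modulo $M$. They showed that, for odd $M$, the performance of random sampling is governed by the number of monomials needed to \emph{represent $\OR_n$ modulo $M$} over $\{-1,1\}^n$. This means writing an integer polynomial that vanishes modulo $M$ at $(1,\dots,1)$ and nowhere else on the cube. Such a polynomial is essentially a $\MOD_M\circ\MOD_2$ circuit. Assuming the polynomial Freiman--Ruzsa conjecture, they deduced a lower bound of $\Omega(n\log n)$ from a theorem of Bhowmick, Dvir and Lovett~\cite{BDL}, and they asked for an unconditional superlinear bound. The conjecture has since been proved by Gowers, Green, Manners and Tao~\cite{GGMT}, which makes $\Omega(n\log n)$ unconditional. This leaves two questions.

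\smallskip
\noindent
{\bf Two layers modulo 6:} \emph{Does $\AND_n$ require $\MOD_6\circ\MOD_6$ circuits of superlinear size?}

\noindent
{\bf Sparse representations:} \emph{Does representing $\OR_n$ modulo $M$ over $\{-1,1\}^n$ require $n^{1+\varepsilon}$ monomials for some $\varepsilon>0$?}

\paragraph{Our results and techniques.} We answer both questions in the affirmative.

\smallskip
\noindent
{\bf Two layers modulo 6.} We show that every $\MOD_6\circ\MOD_6$ circuit for $\AND_n$ has size $\Omega((n/\log n)^{\log_2 3})$. More generally, for every odd prime power $q$ and every $m$, we get a bound $\Omega(n^{1+\varepsilon})$ for $\MOD_{2q}\circ\MOD_m$ circuits, where $\varepsilon>0$ depends only on $m$ (Theorem~\ref{thm:six}).

The proof treats the two primes differently. Working modulo $3$, we build a cube of inputs, of dimension $j$ close to $\log_2 n$, on which the sum entering the output gate is constant. Working in characteristic $2$, we then find a linear combination of the vertices of this cube that cancels all but roughly a $(2/3)^j$ fraction of the bottom gates. If the circuit is small, we can translate the cube without disturbing either the surviving gates or the values modulo $3$. The circuit must then accept a vertex of the translated cube, which is an error.

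\smallskip
\noindent
{\bf Sparse representations.} For every $M$, we show that representing $\OR_n$ modulo $M$ over $\{-1,1\}^n$ takes $\Omega(n^{66/65})$ monomials. What we prove is a density statement: a polynomial with $s$ monomials takes each of its values modulo $M$ on at least a $2^{-O(s^{65/66})}$ fraction of the cube (Theorem~\ref{thm:parity}). It improves the bound on the running time of the algorithm in \cite{BGG}, for general $M$ and $N$ variables, from $2^{O(N/\log N)}$ to $2^{O(N^{65/66})}$.

Here the main step is an exponential sum estimate. Taking a derivative in a random direction discards about half of the monomials. We show that, unless the monomials are already close to linearly independent, it retains noticeably \emph{more} than half of their rank. Logarithmically many derivatives therefore lead to a sum that can be estimated directly. We have not optimized the exponent.

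\smallskip
Both bounds are polynomial, so they fall far short of the conjectured superpolynomial growth. They also do not cover all pairs of moduli. For instance, $\MOD_{15}\circ\MOD_{15}$ is not covered.

\paragraph{Related work.}
Th\'erien~\cite{Therien} proved that modular circuits for $\AND_n$ need a linear number of gates. Chattopadhyay, Goyal, Pudl\'ak and Th\'erien~\cite{CGPT} gave further linear bounds on gates, and slightly superlinear bounds on the number of \emph{wires} in constant depth. Much more is known for circuits that are invariant under permuting the inputs. For these, Pago~\cite{Pago} proved a bound of $2^{\Omega(n^{1/r}\log n)}$ when the modulus has $r\geq2$ distinct prime divisors, matching the construction of \cite{IKK}.

Several of our tools are borrowed. Lemma~\ref{lem:system} is a form of the known exponential bound for a prime power output modulus \cite{BST,GT}; we include a proof because we need its parameters. Building a cube from disjoint sets of variables in order to neutralize one prime is the approach of Tardos and Barrington~\cite{TB} to the \emph{degree} of OR modulo $6$. Bounding correlations by repeated derivatives is standard, see Viola and Wigderson~\cite{VW}. Restrictions that merge Fourier characters are used in the study of Fourier-sparse Boolean functions, for example by Tsang, Wong, Xie and Zhang~\cite{TWXZ}.

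\paragraph{Paper Organization.} Section~\ref{sec:prelim} fixes notation and recalls some standard facts. Section~\ref{sec:system} deals with systems of congruences modulo one prime power. We apply it in Section~\ref{sec:six} to prove the bound for two layers modulo $6$. Section~\ref{sec:parity}, which relies only on Section~\ref{sec:prelim}, contains our results on sparse representations.

\section{Preliminaries and notation}
\label{sec:prelim}

Logarithms are in base $2$. Constants in asymptotic notation may depend on the moduli. Expectations and probabilities over finite sets refer to the uniform distribution. A \emph{form modulo $m$} is a map $\ell(x)=\sum_i a_ix_i \bmod m$ with integer coefficients.

\begin{definition}
An \emph{$(M,m)$-sum of length $s$} is a function $P:\{0,1\}^n\to\Z_M$ given by
\[P(x)=\sum_{i=1}^s\varphi_i(\ell_i(x)),\]
where each $\ell_i$ is a form modulo $m$ and each $\varphi_i:\Z_m\to\Z_M$ satisfies $\varphi_i(0)=0$. We call $P$ \emph{isolating} if $P(x)\neq0$ for all $x\neq0$.
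\end{definition}

\begin{lemma}\label{lem:circuit}
If a $\MOD_M\circ\MOD_m$ circuit with $s$ bottom gates computes $\AND_n$, then there is an isolating $(M,m)$-sum of length $s$ in $n$ variables.
\end{lemma}

\begin{proof}
Feed the circuit the input $(1-x_1,\dots,1-x_n)$. The contribution of the $i$-th bottom gate to the sum at the output gate is a function of one form in $x$. Subtract from each contribution its value at $x=0$, and let $P$ be the total. If $P(x)=0$, then the circuit gives the same answer as for $x=0$, so $x=0$.
\end{proof}

Wires from the input directly to the output gate can be replaced by at most $n$ extra bottom gates, so allowing them does not affect our bounds.

Let $q$ be a power of a prime $p$. For integers $z\geq0$, Lucas' theorem shows that $\binom ze \bmod p$ depends only on $z\bmod q$ when $0\leq e<q$. It also gives
\begin{equation}\label{eq:lucas}
\sum_{e=0}^{q-1}(-1)^e\binom ze\equiv\begin{cases}1,&\text{if }q\mid z,\\0,&\text{otherwise}\end{cases}\pmod p,
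\end{equation}
because the sum equals $(-1)^{q-1}\binom{z-1}{q-1}$ for $z\geq1$. If $z$ is a sum of bits, then $\binom ze$ is their $e$-th elementary symmetric polynomial. We also use the minimum distance of Reed--Muller codes: a polynomial of degree at most $D$ on an $\F_2$-vector space that is nonzero somewhere is nonzero on at least a $2^{-D}$ fraction of the space.

Finally, we need two concentration inequalities.

\begin{theorem}[\cite{Hoeffding}]\label{thm:hoeffding}
Let $Y$ be the average of random variables $Y_1,\dots,Y_g$, each of which is the mean of $L$ independent $\{0,1\}$-valued variables. Then $\Pr[|Y-\E Y|>\tau]\leq2e^{-2\tau^2L}$ for all $\tau>0$.
\end{theorem}

The $Y_i$ need not be independent of each other. Indeed, the bound $\E e^{\theta(Y_i-\E Y_i)}\leq e^{\theta^2/(8L)}$ passes to their average by convexity.

\begin{theorem}[\cite{McDiarmid}]\label{thm:mcdiarmid}
Let $X$ be a function of $N$ independent bits that changes by at most $1$ when one bit is flipped. Then $\Pr[X\leq\E X-\tau]\leq e^{-2\tau^2/N}$ for all $\tau>0$.
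\end{theorem}

\section{Solving congruences modulo a prime power}
\label{sec:system}

We show here that a few sums modulo one prime power have a common nonzero root, even if some forms are required to vanish as well. The tools will be used again, with another prime, in Section~\ref{sec:six}.

Fix a prime $p$ and write $m=p^br$ with $p\nmid r$. Let $\F$ be a field of characteristic $p$ that contains a primitive $r$-th root of unity $\zeta$, and let $R=\{1,\zeta,\dots,\zeta^{r-1}\}$.

\begin{definition}
A \emph{term} with \emph{base} $\alpha\in R^N$ and \emph{degree} at most $d$ is a function $\{0,1\}^N\to\F$ given by $y\mapsto Q(y)\prod_{i}\alpha_i^{y_i}$, where $Q$ is a polynomial of degree at most $d$.
\end{definition}

The product of terms of degrees at most $d$ and $d'$ is a term of degree at most $d+d'$.

\begin{lemma}\label{lem:expand}
Let $\ell$ be a form modulo $m$ on $\{0,1\}^N$. For every $\psi:\Z_m\to\F$, the function $\psi\circ\ell$ is a sum of $r$ terms of degree at most $p^b-1$, whose bases depend only on $\ell$.
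\end{lemma}

\begin{proof}
The functions $\zeta^{cz}$ with $0\leq c<r$ span the functions $\Z_r\to\F$. The functions $\binom ze$ with $0\leq e<p^b$ span the functions $\Z_{p^b}\to\F$, as their table of values is unitriangular. By the Chinese remainder theorem, $\psi$ is a linear combination of the products $\zeta^{cz}\binom ze$. Substitute $z=\sum_ia_iy_i$, where the $a_i$ are nonnegative representatives of the coefficients of $\ell$. Then $\binom ze$ is a polynomial in $y$ of degree at most $e$, and $\zeta^{cz}=\prod_i(\zeta^{ca_i})^{y_i}$. Group the products according to $c$.
\end{proof}

For $\beta\in R^N$ and $f:\{0,1\}^N\to\F$, define the linear functional
\[L_\beta(f):=\sum_{y\in\{0,1\}^N}f(y)\prod_{i:\,y_i=0}(-\beta_i).\]

\begin{lemma}\label{lem:kill}
If $f$ is the indicator function of $\{0\}$, then $L_\beta(f)\neq0$. If $f$ is a term with base $\alpha$ and degree at most $d$, and $\alpha_i=\beta_i$ for more than $d$ indices $i$, then $L_\beta(f)=0$.
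\end{lemma}

\begin{proof}
In the first case $L_\beta(f)=\prod_i(-\beta_i)$. In the second, we may assume that $Q=\prod_{i\in I}y_i$ with $|I|\leq d$. Then $L_\beta(f)=\prod_{i\in I}\alpha_i\prod_{i\notin I}(\alpha_i-\beta_i)$, and one of the factors is zero.
\end{proof}

\begin{lemma}\label{lem:system}
For every prime power $q$ and every $m$, there is an integer $C$ with the following property. Let $P_1,\dots,P_k$ be $(q,m)$-sums of length $s$ in $N$ variables, where $k,s\geq1$, and let $\ell'_1,\dots,\ell'_t$ be forms modulo $m$, where $t\geq0$. If $N\geq C(k\log(2s)+t)$, then all the $P_i$ and $\ell'_i$ vanish at a common nonzero point of $\{0,1\}^N$.
\end{lemma}

\begin{proof}
Let $p$ be the prime dividing $q$, and let $f:\{0,1\}^N\to\F$ be the indicator function of the set of common zeros. We first write $f$ as a sum of few terms.

Consider one of the sums, say $\sum_i\varphi_i(\ell_i(x))$, and view each $\varphi_i$ as taking values in $\{0,\dots,q-1\}$. By \eqref{eq:lucas} and Vandermonde's identity, the indicator function of its zero set is
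\[\sum_{e_1+\dots+e_s<q}\ \prod_{i=1}^s(-1)^{e_i}\binom{\varphi_i(\ell_i(x))}{e_i}.\]
There are at most $(s+1)^{q-1}$ summands. Each has at most $q-1$ factors with $e_i>0$, and each such factor is a function of one form. The indicator function of $\ell'_i(x)=0$ is also a function of one form. Hence, by Lemma~\ref{lem:expand}, $f$ is a sum of at most $T$ terms of degree at most $d$, where
\[T:=((s+1)r)^{(q-1)k}\,r^t\qquad\text{and}\qquad d:=m((q-1)k+t).\]

Choose $\beta\in R^N$ at random. For a fixed base $\alpha$, let $X$ count the indices with $\alpha_i=\beta_i$. Then
\[\Pr[X\leq d]\leq2^d\,\E\,2^{-X}=2^d\Big(1-\frac1{2r}\Big)^N\leq2^de^{-N/(2r)}.\]
If $C$ is large enough, this is less than $1/T$. So for some $\beta$, Lemma~\ref{lem:kill} shows that $L_\beta$ annihilates all the terms, and therefore $f$ is not the indicator function of $\{0\}$. Since $f(0)=1$, there is another common zero.
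\end{proof}

\section{Two layers modulo 6}
\label{sec:six}

We now turn to our first lower bound.

\begin{theorem}\label{thm:six}
Let $q$ be an odd prime power, and let $m=2^br$ with $r\geq3$ odd. Put $\varepsilon:=\log\frac r{r-1}$ and $D:=2^b-1$. Every $\MOD_{2q}\circ\MOD_m$ circuit that computes $\AND_n$ has size
\[\Omega\left(\frac{n^{1+\varepsilon}}{(\log n)^{D+\varepsilon}}\right).\]
In particular, every $\MOD_6\circ\MOD_6$ circuit for $\AND_n$ has size $\Omega\big((n/\log n)^{\log 3}\big)$.
\end{theorem}

Since a $\MOD_m$ gate is also a $\MOD_{3m}$ gate, the theorem gives a bound for every bottom modulus.

By Lemma~\ref{lem:circuit}, it is enough to consider an isolating $(2q,m)$-sum $P=\sum_{i=1}^s\varphi_i\circ\ell_i$ in $n$ variables. Let $C$ be the constant that Lemma~\ref{lem:system} provides for $q$ and $m$, and let $\sigma:=\lceil\log(2s)\rceil$. The theorem will follow from a tradeoff, in which $j$ is the dimension of the cube described in the introduction.

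\begin{lemma}\label{lem:tradeoff}
For every integer $j\geq1$, we have $n<C\big(2^{j+1}\sigma+mj^D2^{-\varepsilon j}s\big)$.
\end{lemma}

\begin{proof}
Put $t:=mj^D2^{-\varepsilon j}s$, and assume that $n\geq C(2^{j+1}\sigma+t)$. Partition the variables into blocks $X_1,\dots,X_j,X$ such that $|X_k|=C2^{k-1}\sigma$ for each $k$. Then $|X|\geq C(2^j\sigma+t)$. Given vectors $h_1,\dots,h_k\in\{0,1\}^n$ with disjoint supports and $y\in\{0,1\}^k$, we write $h(y):=y_1h_1+\dots+y_kh_k$.

\begin{claim}\label{clm:cube}
There are nonzero vectors $h_1,\dots,h_j\in\{0,1\}^n$, with $h_k$ supported on $X_k$, such that $P(h(y))\equiv0\pmod q$ for all $y\in\{0,1\}^j$.
\end{claim}

\begin{proof}
Suppose that $h_1,\dots,h_{k-1}$ have been found, with $P(h(y))\equiv0\pmod q$ for all $y\in\{0,1\}^{k-1}$. For $k=1$ this only says that $P(0)=0$. For each such $y$, and for $x$ supported on $X_k$, the function
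\[x\mapsto P(x+h(y))-P(h(y))\bmod q\]
is a $(q,m)$-sum of length $s$. There are $2^{k-1}$ of these sums. By Lemma~\ref{lem:system} they have a common nonzero root, and we take it as $h_k$.
\end{proof}

From now on, $\F$, $R$ and $L_\beta$ are as in Section~\ref{sec:system} for the prime $p=2$ and the dimension $N=j$. Let $\bar\varphi_i:\Z_m\to\F_2\subseteq\F$ be the reduction of $\varphi_i$ modulo $2$. We say that $\beta\in R^j$ \emph{cancels} the index $i$ if
\[L_\beta\big(y\mapsto\bar\varphi_i(z+\ell_i(h(y)))\big)=0\qquad\text{for every }z\in\Z_m.\]

\begin{claim}\label{clm:cancel}
Some $\beta\in R^j$ cancels all but at most $t$ indices.
\end{claim}

\begin{proof}
Fix $i$. The map $y\mapsto\ell_i(h(y))$ is a form modulo $m$. By Lemma~\ref{lem:expand}, each of the functions above is a sum of $r$ terms of degree at most $D$, and the $r$ bases do not depend on $z$. By Lemma~\ref{lem:kill}, $i$ is cancelled if $\beta$ agrees with each of these bases in more than $D$ positions. For a random $\beta$, this fails with probability at most
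\[r\sum_{e=0}^D\binom je\Big(\frac1r\Big)^e\Big(1-\frac1r\Big)^{j-e}\leq r(D+1)j^D\Big(1-\frac1r\Big)^j=mj^D2^{-\varepsilon j}.\]
So the expected number of indices that are not cancelled is at most $t$.
\end{proof}

Fix such a $\beta$. We apply Lemma~\ref{lem:system} once more, this time on the block $X$, with $2^j$ sums and at most $t$ forms. Together with Claim~\ref{clm:cube}, it gives a nonzero $x\in\{0,1\}^n$ supported on $X$ such that
\begin{enumerate}
\item[(i)] $P(x+h(y))\equiv0\pmod q$ for all $y\in\{0,1\}^j$; and
\item[(ii)] $\ell_i(x)=0$ for every index $i$ that $\beta$ does not cancel.
\end{enumerate}
Define two functions $\{0,1\}^j\to\F_2$ by
\[g(y):=1+P(h(y))\bmod2\qquad\text{and}\qquad g'(y):=1+P(x+h(y))\bmod2.\]
If $g(y)=1$, then $P(h(y))$ vanishes modulo both $2$ and $q$. As $P$ is isolating, this forces $y=0$. Thus $g$ is the indicator function of $\{0\}$, and $L_\beta(g)\neq0$ by Lemma~\ref{lem:kill}.

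Now compare $L_\beta(g)$ and $L_\beta(g')$ one summand at a time. The constant $1$ contributes equally to both. A cancelled index contributes zero to both, by taking $z=0$ and $z=\ell_i(x)$. Every other index contributes equally to both by (ii). Hence $L_\beta(g')=L_\beta(g)\neq0$, and so $g'(y)=1$ for some $y$. For this $y$, the value $P(x+h(y))$ is even, and by (i) it is zero in $\Z_{2q}$. But $x+h(y)$ is a nonzero point of $\{0,1\}^n$, which is impossible because $P$ is isolating.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:six}]
We may assume that $n$ is large and that $s\leq n^2$, so that $\sigma=O(\log n)$. Let $j$ be the largest integer with $C2^{j+1}\sigma\leq n/2$. Then $1\leq j\leq\log n$ and $2^j=\Omega(n/\log n)$. Lemma~\ref{lem:tradeoff} gives
\[s>\frac{n\,2^{\varepsilon j}}{2Cmj^D}=\Omega\left(\frac{n^{1+\varepsilon}}{(\log n)^{D+\varepsilon}}\right).\]
For $m=6$ we have $D=1$ and $1+\varepsilon=\log3$.
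\end{proof}

The factor $2$ in the output modulus is essential to this proof. A linear functional can only certify that some value $g'(y)$ is nonzero, and only in $\F_2$ does that determine the value.

\section{Sparse representations}
\label{sec:parity}

In this section the output modulus is arbitrary, and the bottom gates are parities. We identify $\{0,1\}^n$ with $\F_2^n$.

\begin{theorem}\label{thm:parity}
For every fixed $M$, an $(M,2)$-sum of length $s\geq1$ vanishes on at least a $2^{-O(s^{65/66})}$ fraction of its domain.
\end{theorem}

The plan is to pass to a subspace on which the forms cannot be merged cheaply, and to show that the relevant exponential sums are small there.

\subsection{Spread sets}

Let $V$ be a finite vector space over $\F_2$, with dual $V^*$. For $S\subseteq V^*$ and $h\in V$, put $S_h:=\{\chi\in S:\chi(h)=1\}$. For a subspace $F\subseteq V^*$, let $\rk_F(S)$ be the rank of $S$ in $V^*/F$, and let $\loss_F(S)$ be $|S|$ minus the number of distinct nonzero images of elements of $S$ in $V^*/F$.

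\begin{definition}
Let $\lambda\geq1$. A set $S\subseteq V^*\setminus\{0\}$ is \emph{$\lambda$-spread} if $\loss_F(S)\leq\lambda\dim F$ for every subspace $F\subseteq V^*$.
\end{definition}

Deleting an element never increases the loss, so subsets of a $\lambda$-spread set are $\lambda$-spread. Taking $F=\spn S$ shows that a $\lambda$-spread set $S$ has rank at least $|S|/\lambda$.

\begin{lemma}\label{lem:concentration}
Let $d\in\{1,2\}$, $a\in\F_2^d$ and $0<\eta\leq1$. Consider $N$ ordered $d$-tuples whose $dN$ entries are distinct elements of a $\lambda$-spread set $S$. For a random $h\in V$, let $Z$ count the tuples that take the value $a$ at $h$. Then
\[\Pr\big[|Z-2^{-d}N|>\eta N\big]\leq2\exp\big(-\eta^3N/(16\lambda)\big).\]
\end{lemma}

\begin{proof}
Put $L:=\lfloor\eta N/(4\lambda)\rfloor$. If $L=0$, the bound exceeds $1$. Otherwise $L\geq\eta N/(8\lambda)$.

Among any $2\lambda L$ or more of the tuples, we can find $L$ whose $dL$ entries are linearly independent. To see this, suppose that fewer than $L$ have been chosen, and let $F$ be the span of their entries. A tuple that is dependent modulo $F$ has an entry in $F$, or two entries that agree modulo $F$. We can delete one entry of every such tuple from $S$ without changing the set of nonzero images. So there are at most $\loss_F(S)<2\lambda L$ such tuples, including those already chosen, and we can choose another one.

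Repeating this, we arrange the tuples into batches of size $L$, with fewer than $2\lambda L\leq\eta N/2$ left over. Within a batch, the values at $h$ are independent and uniform. The lemma follows from Theorem~\ref{thm:hoeffding} with $\tau=\eta/2$.
\end{proof}

The next lemma is the heart of the argument. It shows that passing from $S$ to $S_h$ shrinks the size faster than the rank.

\begin{lemma}\label{lem:growth}
For every $0<\delta<1$ there is a $c>0$ with the following property. Let $S$ be $\lambda$-spread, let $F\subseteq V^*$ be a subspace, and let $B\subseteq S$ be a basis of $S$ modulo $F$, of size $\rho\geq1$. If $\rk_F(S\setminus B)\geq\delta\rho$, then a random $h\in V$ satisfies
\[|S_h|\leq\Big(\frac12+\frac\delta{2000}\Big)|S|\qquad\text{and}\qquad\rk_F(S_h)\geq\Big(\frac12+\frac\delta{70}\Big)\rho\]
with probability at least $1-6e^{-c\rho/\lambda}$.
\end{lemma}

\begin{proof}
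Put $\eta:=\delta/2000$. Call an event \emph{likely} if it fails with probability at most $2e^{-c\rho/\lambda}$, where $c>0$ depends only on $\delta$. By Lemma~\ref{lem:concentration}, the bound on $|S_h|$ is likely, and so is $|B_h|\geq(\frac12-\eta)\rho$. Let $I\subseteq S\setminus B$ be a basis of $S\setminus B$ modulo $F$, and put $a:=|I|$, so that $\delta\rho\leq a\leq\rho$. Since $\frac1{64}-\frac1{1000}>\frac1{70}$, it remains to show that the following is likely:
\begin{equation}\label{eq:gain}
\rk_F(S_h)\geq|B_h|+a/64-\eta a.
\end{equation}

Let $A$ be the $I\times B$ matrix whose rows express the elements of $I$ in the basis $B$, modulo $F$. Choose $I'\subseteq I$ and disjoint sets $J_1,J_2\subseteq B$, all of the same size $k\geq0$, such that the submatrices $A[I',J_1]$ and $A[I',J_2]$ are invertible and $k$ is as large as possible.

\smallskip
\noindent
\emph{Case 1: $k\geq a/16$.}
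As $A[I',J_2]$ is invertible, the set $I'\cup J_1$ is linearly independent. Its $2k$ values at $h$ are therefore independent uniform bits. Let $X$ be the rank of $A[I'_h,J_1\setminus S_h]$. The rows of $A[I'_h,J_1]$ are independent, so this matrix has $|I'_h|$ independent columns. Given $I'_h$, each of these columns lies outside $S_h$ with probability $\frac12$. Hence $\E X\geq k/4$. Flipping one bit changes $X$ by at most $1$, so $X\geq(\frac14-\eta)k$ is likely by Theorem~\ref{thm:mcdiarmid}. Finally, $\rk_F(S_h)\geq|B_h|+X$, because the elements of $B_h$ have zero coordinates on $J_1\setminus S_h$. This gives \eqref{eq:gain}.

\smallskip
\noindent
\emph{Case 2: $k<a/16$.}
Put $W:=F+\spn(I'\cup J_1\cup J_2)$ and $w:=\dim(W/F)$. Then $w\leq3k<3a/16$.

\begin{claim}
Every $\chi\in I\setminus W$ is congruent modulo $W$ to some $b(\chi)\in B$.
\end{claim}

\begin{proof}
For $i=1,2$, add rows indexed by $I'$ to the row of $\chi$ so as to clear its entries on $J_i$. Let $T_i$ be the support of the resulting row outside $J_1\cup J_2$. Then $\chi\equiv\sum_{b\in T_i}b$ modulo $W$, and in particular $T_i\neq\emptyset$. If there were distinct $b_1\in T_1$ and $b_2\in T_2$, then both matrices $A[I'\cup\{\chi\},J_i\cup\{b_i\}]$ would be invertible, contrary to the choice of $k$. So $T_1$ and $T_2$ are the same singleton.
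\end{proof}

Let $I''\subseteq I$ be a basis of $I$ modulo $W$. Then $|I''|\geq a-w>13a/16$, and the elements $b(\chi)$ for $\chi\in I''$ are distinct. Let $Z$ count the $\chi\in I''$ with $\chi\in S_h$ and $b(\chi)\notin S_h$. By Lemma~\ref{lem:concentration} with $d=2$, the event $Z\geq(\frac14-\eta)|I''|$ is likely. Modulo $W$, the span of $S_h$ contains $|B_h|+Z$ distinct elements of $B$, namely those of $B_h$ and the partners of the $Z$ counted elements. Therefore
\[\rk_F(S_h)\geq\rk_W(S_h)\geq|B_h|+Z-w\geq|B_h|+\frac{13a}{64}-\eta a-\frac{12a}{64},\]
which is \eqref{eq:gain}.
\end{proof}

\subsection{Bounding exponential sums}

Throughout this subsection, $M\geq3$ is odd and $\omega:=e^{2\pi i/M}$.

\begin{definition}
A \emph{phase} with \emph{support} $\Lambda\subseteq V^*\setminus\{0\}$ is a function on $V$ given by
\[u(x)=\xi\prod_{\chi\in\Lambda}\omega^{a_\chi(-1)^{\chi(x)}},\]
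where $|\xi|=1$ and every $a_\chi\in\Z_M$ is nonzero. For $K\geq1$, a function $v$ from $V$ to the unit circle is \emph{$K$-biased} if $|\E v|\geq2^{1-K}$.
\end{definition}

Put $\partial_hv(x):=v(x)\overline{v(x+h)}$. If $u$ is a phase with support $\Lambda$, then $\partial_hu$ is a phase with support $\Lambda_h$. Indeed, its coefficients are the $2a_\chi$ for $\chi\in\Lambda_h$, and these are nonzero since $M$ is odd. Moreover, $|\E v|^2=\E_h\E_x\,\partial_hv(x)$. By averaging, we get:
\begin{equation}\label{eq:cs}
\text{if $v$ is $K$-biased, then }\Pr_h[\partial_hv\text{ is $2K$-biased}]\geq2^{1-2K}.
\end{equation}

\begin{definition}
Fix $\lambda\geq1$. A \emph{state} $(u,K,S,F)$ consists of a $K$-biased phase $u$ with $\lambda$-spread support $\Lambda$, a set $S\subseteq\Lambda$, and a subspace $F\supseteq\Lambda\setminus S$ with $\rho:=\rk_F(S)\geq1$. Its \emph{density} is $|S|/\rho$, and its \emph{quality} is $\rho/K$.
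\end{definition}

The density is always at least $1$. We first show that a density close to $1$ forces a bounded quality, and then that quality can be spent to lower the density. Define $\delta_0\in(0,1)$ by $2^{-2\delta_0}=\cos(\pi/(2M))$.

\begin{lemma}\label{lem:base}
A state of density at most $1/(1-\delta_0)$ has quality at most $1/\delta_0$.
\end{lemma}

\begin{proof}
The factor of $u$ belonging to $\chi$ is $\cos\theta+i(-1)^{\chi(x)}\sin\theta$, where $\theta=2\pi a_\chi/M$. As $M\nmid4a_\chi$, the angle $\theta$ is at distance at least $\pi/(2M)$ from every multiple of $\pi/2$. So $|\cos\theta|$ and $|\sin\theta|$ are at most $2^{-2\delta_0}$.

Expand the factors belonging to $S$. This gives one summand for each $T\subseteq S$, of absolute value at most $2^{-2\delta_0|S|}$. The product of the other factors is a linear combination of characters $(-1)^{\chi(x)}$ with $\chi\in F$. So the summand of $T$ has mean zero unless $\sum_{\chi\in T}\chi\in F$. The number of such sets $T$ is $2^{|S|-\rho}\leq2^{\delta_0|S|}$. Hence $2^{1-K}\leq|\E u|\leq2^{-\delta_0|S|}\leq2^{-\delta_0\rho}$.
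\end{proof}

\begin{lemma}\label{lem:round}
Let $0<\delta<1$ and $\gamma:=2/\log(1+\delta/40)$. There is a constant $C_\delta$ such that, from any state of density $t$ and quality $\kappa\geq C_\delta\lambda t^\gamma$, we can obtain a state of density at most $1/(1-\delta)$ and quality at least $(1-\delta)t^{-\gamma}\kappa$.
\end{lemma}

\begin{proof}
Let $c$ be as in Lemma~\ref{lem:growth}. Choose $C_\delta$ so that $6e^{-cC_\delta K}<2^{1-2K}$ for all $K\geq1$. Consider a state $(u,K,S,F)$ of quality at least $C_\delta\lambda$, and let $B\subseteq S$ be a basis of $S$ modulo $F$, of size $\rho$.

Suppose that $\rk_F(S\setminus B)\geq\delta\rho$. By \eqref{eq:cs} and the choice of $C_\delta$, there is an $h$ for which $\partial_hu$ is $2K$-biased and both conclusions of Lemma~\ref{lem:growth} hold. We move to the state $(\partial_hu,2K,S_h,F)$. This step divides the quality by at most $4$, and it divides the density by at least
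\[\frac{1+\delta/35}{1+\delta/1000}\geq1+\frac\delta{40}.\]

Start from the given state and repeat this step. If $i$ steps have been made, then $(1+\delta/40)^i\leq t$, that is, $4^i\leq t^\gamma$. So the quality is still at least $t^{-\gamma}\kappa\geq C_\delta\lambda$. Since $i$ is bounded, we reach a state of quality at least $t^{-\gamma}\kappa$ in which $\rk_F(S\setminus B)<\delta\rho$. Put $F':=F+\spn(S\setminus B)$. Then $\rk_{F'}(B)>(1-\delta)\rho$, and $(u,K,B,F')$ is the required state.
\end{proof}

We can now prove the estimate. The polynomial $Q$ in its statement will account for the even part of the output modulus.

\begin{lemma}\label{lem:bias}
For all integers $D\geq0$ and $K\geq1$ there is a constant $C_0=C_0(M,D,K)$ with the following property. Let $u$ be a phase whose support is $\lambda$-spread and has size at least $C_0\lambda^{65}$, and let $Q:V\to\F_2$ be a polynomial of degree at most $D$. Then $|\E\,(-1)^Qu|<2^{1-K}$.
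\end{lemma}

\begin{proof}
Suppose that $(-1)^Qu$ is $K$-biased, and let $\Lambda$ be the support of $u$. Each step below is valid when $C_0$ is large enough in terms of $M$, $D$ and $K$.

By \eqref{eq:cs} and Lemma~\ref{lem:concentration}, there is an $h$ such that $\partial_h((-1)^Qu)$ is $2K$-biased and $|\Lambda_h|\geq|\Lambda|/3$. Taking this derivative lowers the degree of $Q$, unless $Q$ is already constant. After $D$ such steps, we have a $2^DK$-biased phase $u'$ whose support $\Lambda'\subseteq\Lambda$ has size at least $3^{-D}|\Lambda|$. The rank of $\Lambda'$ is at least $|\Lambda'|/\lambda$. So the state $(u',2^DK,\Lambda',\{0\})$ has density at most $\lambda$ and quality at least $C_1\lambda^{64}$, where $C_1:=C_0/(6^DK)$.

Apply Lemma~\ref{lem:round} with $\delta=9/10$, for which $\gamma=2/\log(1.0225)<63$. We get a state of density at most $10$ and quality at least $C_1\lambda/10$. Apply the lemma again with $\delta=\delta_0$. We get a state of density at most $1/(1-\delta_0)$ and quality at least $c_1C_1$, where $c_1>0$ depends only on $M$. For large $C_0$, this contradicts Lemma~\ref{lem:base}.
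\end{proof}

\subsection{Counting the zeros}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
Write $M=2^bM'$ with $M'$ odd. An $(M,2)$-sum $P$ is the reduction modulo $M$ of $Y(x)=\sum_{i=1}^sw_i[\ell_i(x)]$, where the $w_i$ are nonnegative integers and $[\ell_i(x)]$ is the bit $\ell_i(x)$ viewed as an integer.

By \eqref{eq:lucas}, the indicator function of $2^b\mid Y(x)$ is a sum of elementary symmetric polynomials in the forms $\ell_i$, where $\ell_i$ is repeated $w_i$ times. It is therefore a polynomial $Q$ over $\F_2$ of degree at most $D:=2^b-1$, with $Q(0)=1$. So $Q=1$ on at least a $2^{-D}$ fraction of every subspace. This proves the theorem if $M'=1$, and we assume that $M'\geq3$.

Choose an integer $K$ with $2^{1-K}\leq2^{-D}/(2M')$. Let $C_0:=C_0(M',D,K)$ be as in Lemma~\ref{lem:bias}, and put $\lambda:=s^{1/66}$. For a subspace $U\subseteq\F_2^n$, let $\Lambda(U)\subseteq U^*$ be the set of nonzero restrictions of the $\ell_i$. Since $2$ is invertible modulo $M'$ and $[z]=(1-(-1)^z)/2$, we can write
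\[Y(x)\equiv a_0+\sum_{\chi\in\Lambda(U)}a_\chi(-1)^{\chi(x)}\pmod{M'}\qquad\text{for }x\in U.\]
For $k\in\Z_{M'}$, put $\Lambda^k(U):=\{\chi\in\Lambda(U):ka_\chi\neq0\}$. With $\omega:=e^{2\pi i/M'}$, the function $\omega^{kY}$ is a phase on $U$ with support $\Lambda^k(U)$.

Start with $U=\F_2^n$, and apply the following two operations for as long as possible.
\begin{enumerate}
\item[(a)] If $\loss_F(\Lambda(U))>\lambda\dim F$ for a subspace $F\subseteq U^*$, replace $U$ by the common kernel of $F$.
\item[(b)] If $\omega^{kY}$ is not constant on $U$ and $|\Lambda^k(U)|<C_0\lambda^{65}$, replace $U$ by the common kernel of $\Lambda^k(U)$.
\end{enumerate}
Operation (a) lowers $\dim U$ by $\dim F$ and lowers $|\Lambda(U)|$ by more than $\lambda\dim F$. No operation increases $|\Lambda(U)|$. Operation (b) makes $\omega^{kY}$ constant, so it occurs at most once for each $k$. The final subspace $U$ therefore has codimension at most
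\[s/\lambda+M'C_0\lambda^{65}=O(s^{65/66}).\]

It remains to show that $P$ vanishes on a constant fraction of $U$. We have
\[\Pr_{x\in U}[P(x)=0]=\frac1{M'}\sum_{k\in\Z_{M'}}\E_{x\in U}\left[\frac{1-(-1)^{Q(x)}}2\,\omega^{kY(x)}\right].\]
If $\omega^{kY}$ is constant on $U$, as it is for $k=0$, then it equals $1$, and the expectation is at least $2^{-D}$. For every other $k$, the support $\Lambda^k(U)$ is $\lambda$-spread and has size at least $C_0\lambda^{65}$. By Lemma~\ref{lem:bias}, applied with the polynomials $0$ and $Q$, the expectation then has absolute value at most $2^{-D}/(2M')$. Hence the probability is at least $2^{-D}/(2M')$.
\end{proof}

\begin{corollary}
For every fixed $M$, a $\MOD_M\circ\MOD_2$ circuit for $\AND_n$ has size $\Omega(n^{66/65})$, and a polynomial that represents $\OR_n$ modulo $M$ over $\{-1,1\}^n$ has $\Omega(n^{66/65})$ monomials.
\end{corollary}

\begin{proof}
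A circuit with $s$ bottom gates gives an isolating $(M,2)$-sum of length $s$ by Lemma~\ref{lem:circuit}. So does a polynomial with $s$ monomials, once we substitute $(-1)^{x_i}$ for its variables and subtract from each monomial its value at $x=0$. An isolating sum vanishes on a $2^{-n}$ fraction of its domain. Thus $n=O(s^{65/66})$ by Theorem~\ref{thm:parity}.
\end{proof}

\begin{corollary}
Fix $M$. Given a linear system over $\F_2$ in $N$ variables and a residue $a\in\Z_M$, a randomized algorithm finds a solution of Hamming weight $a$ modulo $M$, if one exists, with probability at least $2/3$. Its running time is $2^{O(N^{65/66})}$ plus a polynomial in the input size.
\end{corollary}

\begin{proof}
As in \cite{BGG}, solve the system by Gaussian elimination and test uniformly random solutions. Suppose that $x^*$ is a solution of the required weight, and let $V$ be the solution space of the homogeneous system. For $v\in V$, the Hamming weight of $x^*+v$ minus that of $x^*$ is $\sum_{i=1}^N(-1)^{x^*_i}[v_i]$. In coordinates on $V$, this is an $(M,2)$-sum of length $N$ once reduced modulo $M$. By Theorem~\ref{thm:parity}, each trial succeeds with probability at least $2^{-O(N^{65/66})}$.
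\end{proof}

\end{document}
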